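\documentclass[reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wh}{\mathit{Wh}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\re}{Re}

\title{On the least volumes of cusped surface bundles and hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $g$ we find the unique hyperbolic $3$-manifold of least volume that fibres over the circle with fibre a once-punctured surface of genus $g$. This is the cusped counterpart of a problem that Aaber and Dunfield solved conditionally for closed surfaces of large genus; our result is unconditional. For every sufficiently large $c$ we also find the hyperbolic knot of least volume with crossing number $c$. It is the twist knot unless $c\equiv\pm6 \bmod 20$, when it is a closed $5$-braid. Finally, we show that almost all of these $5$-braid knots have complements that are determined by their volumes amongst orientable cusped hyperbolic $3$-manifolds.
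\end{abstract}

\maketitle

\section{Introduction}

By the work of J{\o}rgensen and Thurston \cite{Th}, the volumes of hyperbolic $3$-manifolds form a well ordered set, so every nonempty class of such manifolds has a member of least volume. In this paper we identify that member for surface bundles with a given punctured fibre, and for knots with a given crossing number. Throughout, hyperbolic manifolds are complete, orientable and of finite volume, and a knot is not distinguished from its mirror image.

Cao and Meyerhoff \cite{CM} found the smallest cusped manifolds. Gabai, Meyerhoff and Milley \cite{GMM} listed the one-cusped manifolds of volume up to $2.848$, and Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{GHMTY} extended the list to $3.07$. These lists settle our problems in finitely many cases. Agol \cite{Ag} proved that the smallest two-cusped manifolds are the Whitehead link complement $\Wh$ and its sister $W$. Both have volume $V_8=3.6638\ldots$, the volume of a regular ideal octahedron.

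Let $\Sigma_{g,n}$ be the surface of genus $g$ with $n$ punctures, and let $v(g,n)$ be the least volume of a hyperbolic $\Sigma_{g,n}$-bundle over the circle. Kin, Kojima and Takasawa \cite[Section 4.2]{KKT} asked which bundles realise this minimum, and recorded the answer for the discs with three and five punctures. Aaber and Dunfield \cite{AD} proposed an answer for $n=0$. They proved it for large $g$ under the assumption, still conjectural, that closed hyperbolic $3$-manifolds with $b_1\ge2$ have volume at least $V_8$.

\medskip
Our first main result (Theorem \ref{bundles}) answers the question of Kin, Kojima and Takasawa for all once-punctured surfaces of large genus, with no unproved hypothesis. The minimiser is a unique, explicit Dehn filling of $W$, and
$$
v(g,1)=
\begin{cases}
V_8-5\pi^2/g^2+O(g^{-3}) & \text{if } g\not\equiv3 \bmod 5,\\
V_8-\pi^2/(5g^2)+O(g^{-3}) & \text{if } g\equiv3 \bmod 5.
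\end{cases}
$$
In particular $v(g,1)>v(g+1,1)$ for infinitely many $g$. The theorem also finds the minimiser for all but finitely many of the pairs $(g,n)$ with $n\ge1$ and $v(g,n)<V_8$, and it shows that $v(g,2)=v(1,n)=V_8$ for large $g$ and $n$.

\medskip
Our second main result (Theorem \ref{knots}) concerns knots. The twist knots are the familiar examples with many crossings and small volume, and the census of simple knots \cite{CKP} shows that twisted torus knots can compete with them. We prove that, for large $c$, the twist knot is the unique knot of least volume with crossing number $c$, except when $c\equiv\pm6\bmod20$. In those two classes the unique minimiser is the closure $K_k$ of the $5$-braid
$$\sigma_1^3\sigma_2\sigma_3\sigma_4\,(\sigma_1\sigma_2\sigma_3\sigma_4)^{5k},\qquad |20k+6|=c.$$

\medskip
In the last part of the paper (Theorem \ref{determined}) we show that all but finitely many knots of volume below $V_8$ are determined by their volumes amongst hyperbolic knots. For a set of $k$ of density one, the complement of $K_k$ is determined by its volume amongst all cusped manifolds. Hodgson and Masai \cite[Theorem 4.1]{HM} found infinitely many fillings of $W$ with this last property. Their slopes have prime squared length, so applying their argument to the knots $K_k$ would require, at the least, infinitely many primes of the form $25k^2+14k+2$. We use equidistribution and the transcendence of $\pi$ instead.

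\medskip
The proofs owe much to earlier work. The reduction to fillings of $W$ by a geometric limit argument, the description of the fibrations of $W$, and the arithmetic of their genera follow \cite{AD}; see also Kin and Takasawa \cite{KT}. In the cusped setting, a theorem of Agol takes the place of the conjecture assumed in \cite{AD}. From \cite{HM} we take the technique of separating volumes by gaps between squared slope lengths.

We do not settle the closed case, and our results are not effective: the compactness argument gives no bound on the finitely many exceptions.

\medskip
The paper is organised as follows. Section \ref{small} reduces our problems to fillings of $W$ and $\Wh$ and recalls the expansions of their volumes. Section \ref{sister} describes the fillings of one cusp of $W$. Sections \ref{sec.bundles}, \ref{sec.knots} and \ref{sec.det} prove the three main results, and Section \ref{questions} lists some open questions.

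\section{Cusped manifolds of volume less than $V_8$}\label{small}

We use two standard facts (see \cite{Th} or \cite[Chapter E]{BP}).

\smallskip\noindent
{\em Hyperbolic Dehn filling.} After excluding finitely many slopes on each cusp of a hyperbolic manifold $N$, every filling of some or all of its cusps is hyperbolic. Every hyperbolic filling has volume less than $\vol(N)$.

\smallskip\noindent
{\em Compactness.} An infinite sequence of distinct hyperbolic manifolds of volume at most $V$ has a subsequence obtained by filling a fixed nonempty set of cusps of one hyperbolic manifold of volume at most $V$.

\smallskip
We also need the following result.

\begin{thm}[Agol {\cite[Theorems 3.5 and 3.6]{Ag}}]\label{agol}
\leavevmode
\begin{enumerate}
\item[(a)] A cusped hyperbolic manifold containing a closed, two-sided, essential surface has volume at least $V_8$.
\item[(b)] A two-cusped hyperbolic manifold has volume at least $V_8$, with equality only for $W$ and $\Wh$.
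\end{enumerate}
\end{thm}

By filling all but two cusps, we see that manifolds with three or more cusps have volume greater than $V_8$.

\begin{prop}\label{reduction}
\leavevmode
\begin{enumerate}
\item[(a)] A cusped hyperbolic manifold $M$ with $\vol(M)<V_8$ has one cusp and $b_1(M)=1$. In particular it is a $\Sigma_{g,n}$-bundle for at most one pair $(g,n)$.
\item[(b)] All but finitely many such $M$ are obtained by filling one cusp of $W$ or of $\Wh$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Theorem \ref{agol}(b) and the remark after it, $M$ has one cusp. So the restriction $H^1(M;\Q)\to H^1(\partial M;\Q)$ has rank one. If $b_1(M)\ge2$, a nonzero integral class in the kernel is dual to a closed oriented surface. After compressing, some component is incompressible and non-separating, hence essential. This contradicts Theorem \ref{agol}(a). Thus $b_1(M)=1$, and the fibre of any fibration is dual to a generator of $H^1(M;\Z)$.

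(b) Otherwise apply compactness to an infinite sequence of counterexamples. The resulting manifold $N$ has volume at most $V_8$. It has at least two cusps, since one is filled and one is not. So $N$ is $W$ or $\Wh$ and exactly one cusp is filled, which is a contradiction.
\end{proof}

Both $W$ and $\Wh$ have a symmetry exchanging the cusps, so it is enough to fill the first. To a slope $(p,q)$ on that cusp we attach a Gaussian integer $w$, defined up to sign, and a number $Q$. The latter is the squared length of the slope on a cusp torus of area one. We also fix a constant $\gamma_N$ for each manifold:
\begin{equation}\label{data}
\begin{array}{llll}
N=W: & w=p+qi, & Q=|w|^2, & \gamma_W=1+3i;\\[2pt]
N=\Wh: & w=p+(2-2i)q, & Q=|w|^2/2, & \gamma_{\Wh}=2.
\end{array}
\end{equation}
For $W$ we use the basis $(\mu_1,\lambda_1)$ of \cite{AD}, recalled in Section \ref{sister}. For $\Wh$ we use the meridian and longitude, with the handedness for which $(1,1)$ filling gives the figure eight knot complement.

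Put $\theta=\arg w$. The Neumann--Zagier expansion \cite{NZ} for the filled manifold $M$ is
\begin{equation}\label{NZ}
V_8-\vol(M)=\frac{\pi^2}{Q}-\frac{\pi^4\re(\gamma_Ne^{4i\theta})}{24\,Q^2}+O(Q^{-3}).
\end{equation}
The coefficients for $W$ were computed in \cite{AD}, and those for $\Wh$ come from \cite{NR}. Both expansions are written out in \cite[Examples 5.3 and 5.4]{HM}. To compare with the formula there, note that
$$\re\big((1+3i)(p+qi)^4\big)=p^4-12p^3q-6p^2q^2+12pq^3+q^4.$$

As in \cite[Section 2]{HM}, it is convenient to invert \eqref{NZ}. For $\vol(M)<V_8$ define
$$E(M)=\frac{\pi^2}{V_8-\vol(M)},$$
which is a strictly increasing function of the volume.

\begin{prop}\label{expansion}
Let $h_N(\theta)=\frac{\pi^2}{24}\re(\gamma_Ne^{4i\theta})$. The hyperbolic fillings $M$ of the first cusp of $N\in\{W,\Wh\}$ satisfy
$$E(M)=Q+h_N(\theta)+O(1/Q).$$
In particular there is a constant $C$ with $|E(M)-Q|\le C$ for all of them.
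\end{prop}

\begin{proof}
The right side of \eqref{NZ} equals $(\pi^2/Q)\big(1-h_N(\theta)/Q+O(Q^{-2})\big)$. Taking reciprocals gives the claim for large $Q$, and only finitely many slopes remain.
\end{proof}

\section{Dehn filling on one cusp of the Whitehead sister}\label{sister}

We regard $W$ as a compact manifold with boundary tori $\partial_1W$ and $\partial_2W$. The following facts are from \cite[Section 2]{AD}.

\begin{enumerate}
\item[(W1)] The group $H_1(W;\Z)$ is free with basis $x,y$. There are bases $(\mu_j,\lambda_j)$ of $H_1(\partial_jW;\Z)$, in which the cusps are square, such that
$$(\mu_1,\lambda_1)\mapsto(2x+y,\,-x+2y),\qquad(\mu_2,\lambda_2)\mapsto(x+2y,\,2x-y).$$
\item[(W2)] Write $(a,b)$ for the class in $H^1(W;\Z)$ with values $a$ on $x$ and $b$ on $y$. Its Thurston norm is $2\max(|a|,|b|)$. A primitive class is fibred unless $|a|=|b|$.
\item[(W3)] Every signed permutation of $x,y$ is induced by a symmetry of $W$.
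\item[(W4)] $W$ is the exterior of the link formed by the closure of the $5$-braid $\beta=\sigma_1^3\sigma_2\sigma_3\sigma_4$ and its axis. The closed braid has meridian $\lambda_1$. The axis has meridian $m$ and longitude $l$, where $\mu_2=l-4m$ and $\lambda_2=l-3m$.
\end{enumerate}

By (W1) the two boundary tori have different images in $H_1(W;\Z)$. The rotations in (W3) preserve each image and the reflections exchange them. So the rotations preserve each cusp and the reflections exchange the cusps.

Let $(a,b)$ be primitive. Its restriction to $\partial_jW$ has image $d_j\Z$, where
$$d_1=\gcd(2a+b,\,2b-a),\qquad d_2=\gcd(a+2b,\,2a-b).$$
Each $d_j$ divides $5a$ and $5b$, so it is $1$ or $5$. We have $d_1=5$ exactly when $5\mid 2a+b$, and $d_2=5$ exactly when $5\mid a+2b$. These conditions cannot both hold, since $a$ and $b$ are coprime. As $(2a+b)(a+2b)\equiv2(a^2+b^2)\bmod5$, one of them holds exactly when $5\mid a^2+b^2$.

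Let $W(a,b)$ be the result of filling $\partial_1W$ along the slope on which $(a,b)$ vanishes. This slope is $\big((a-2b)\mu_1+(2a+b)\lambda_1\big)/d_1$, so
\begin{equation}\label{slope}
w=\frac{(1+2i)(a+bi)}{d_1},\qquad Q=\frac{5(a^2+b^2)}{d_1^2}.
\end{equation}
Every slope on $\partial_1W$ arises in this way. The quarter turn gives $W(a,b)\cong W(-b,a)$ and multiplies $w$ by $i$. Call $(a,b)$ {\em admissible} if it is primitive and $a>|b|$. Then, up to a symmetry, every filling of one cusp of $W$ is $W(1,1)$ or is $W(a,b)$ for an admissible pair.

\begin{lem}\label{types}
For every primitive pair, $H_1(W(a,b);\Z)\cong\Z\oplus\Z/(5/d_1)$. If $(a,b)$ is admissible then $W(a,b)$ fibres over the circle, with fibre as in the following table.
$$
\begin{array}{c|c|c|c|c}
\text{type} & \text{condition} & (d_1,d_2) & \text{fibre} & Q\\ \hline
\mathrm{I} & 5\mid 2a+b & (5,1) & \Sigma_{a-2,1} & (a^2+b^2)/5\\
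\mathrm{II} & 5\nmid a^2+b^2 & (1,1) & \Sigma_{a,1} & 5(a^2+b^2)\\
\mathrm{III} & 5\mid a+2b & (1,5) & \Sigma_{a-2,5} & 5(a^2+b^2)
\end{array}
$$
\end{lem}

\begin{proof}
By (W1) the filling slope maps to $(5/d_1)(-bx+ay)$, which gives the homology. For an admissible pair, (W2) gives a fibre in $W$ of Euler characteristic $-2a$. It is connected and has $d_j$ boundary circles on $\partial_jW$, so its genus is
\begin{equation}\label{genus}
a+1-(d_1+d_2)/2.
\end{equation}
The fibration extends over the filling, which caps off the circles on $\partial_1W$. The last column is \eqref{slope}.
\end{proof}

\section{Punctured surface bundles of least volume}\label{sec.bundles}

For $g\not\equiv3\bmod5$, let $b_g$ be the integer of least absolute value with
$$\gcd(g+2,b_g)=1\quad\text{and}\quad b_g\equiv-2(g+2)\bmod5.$$
It exists by the Chinese remainder theorem. It is unique because the residue $-2(g+2)$ differs from its negative. For $g\equiv3\bmod5$, let $r_g$ be the least of $2,3,5$ that does not divide $g$. The numbers $|b_g|$ and $r_g$ also define the closed bundles of \cite[Section 3]{AD}. Here the signs matter, because only one cusp is filled.

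\begin{thm}\label{bundles}
The following statements hold for all but finitely many pairs $(g,n)$ with $n\ge1$.
\begin{enumerate}
\item[(i)] If $g\not\equiv3\bmod5$, the unique hyperbolic $\Sigma_{g,1}$-bundle of least volume is $W(g+2,b_g)$, and $v(g,1)=V_8-5\pi^2/g^2+O(g^{-3})$.
\item[(ii)] If $g\equiv3\bmod5$, the unique hyperbolic $\Sigma_{g,1}$-bundle of least volume is $W(g,-r_g)$, and $v(g,1)=V_8-\pi^2/(5g^2)+O(g^{-3})$.
\item[(iii)] If $g\not\equiv3\bmod5$, the unique hyperbolic $\Sigma_{g,5}$-bundle of least volume is $W(g+2,-b_g)$, and $v(g,5)=V_8-\pi^2/(5g^2)+O(g^{-3})$.
\item[(iv)] In every other case $v(g,n)\ge V_8$. Equality holds if $n=2$, if $g=1$, or if $n=6$ and $g\not\equiv3\bmod5$.
\end{enumerate}
\end{thm}

We need two lemmas. The first is in \cite[Section 3]{AD}, where the argument is attributed to Hildebrand.

\begin{lem}\label{smallb}
$b_g=O(\log g)$.
\end{lem}

\begin{proof}
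Put $a=g+2$. If $a\equiv\pm2\bmod5$ then $b_g=\pm1$. If $a\equiv\pm1\bmod5$ then $|b_g|\le p$ for every prime $p\equiv\pm2\bmod5$ that does not divide $a$. By the prime number theorem for progressions, the product of the primes $p\equiv\pm2\bmod5$ up to $T$ is $e^{(1/2+o(1))T}$. For large $a$ and $T=3\log a$ this exceeds $a$, so one of these primes does not divide $a$.
\end{proof}

The gaps between the competing values of $Q$ can be as small as $1$, so the bound $|E-Q|\le C$ cannot separate them by itself. However, it forces the competing slopes to be almost parallel, and then their error terms almost cancel.

\begin{lem}\label{order}
Fix $B>0$ and let $a$ be sufficiently large. If $(a,b_0)$ and $(a,b)$ are admissible pairs of the same type, with $|b_0|\le B\log a$ and $|b|>|b_0|$, then
$$\vol(W(a,b))>\vol(W(a,b_0)).$$
\end{lem}

\begin{proof}
Let $Q_0,\theta_0,E_0$ and $Q,\theta,E$ be the quantities attached to the two fillings. Both fillings are hyperbolic for large $a$, because $Q>Q_0\ge a^2/5$. Since $Q$ and $Q_0$ are integers, $Q-Q_0\ge1$.

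Suppose $E\le E_0$. Proposition \ref{expansion} gives
$$(b^2-b_0^2)/5\le Q-Q_0\le2C,$$
so $b=O(\log a)$. By \eqref{slope} we may take $\theta=\arg(1+2i)+\arctan(b/a)$, and similarly for $\theta_0$. Hence $\theta-\theta_0=O(a^{-1}\log a)$. Applying Proposition \ref{expansion} again,
$$E-E_0=Q-Q_0+O(a^{-1}\log a)>0$$
for large $a$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bundles}]
Each component of the Whitehead link bounds a once-punctured torus disjoint from the other component. This surface survives when the other cusp is filled, and its class is primitive because it meets a meridian once. If the filling is hyperbolic then it has $b_1=1$, by Proposition \ref{reduction}(a). Since fibres minimise the Thurston norm \cite{Th2}, any fibre of it has $|\chi|\le1$.

By Proposition \ref{reduction}, after discarding finitely many pairs $(g,n)$, every hyperbolic $\Sigma_{g,n}$-bundle of volume less than $V_8$ is therefore $W(a,b)$ for an admissible pair. Its fibre is the one given by Lemma \ref{types}. Conversely, $W(a,b)$ is hyperbolic of volume less than $V_8$ whenever $a$ is large. So in (i)--(iii) we need only compare these fillings.

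\smallskip
(i) The candidates have type I with $a=g+2$, or type II with $a=g$. By Lemmas \ref{smallb} and \ref{order}, the pair $(g+2,b_g)$ is admissible and gives strictly smaller volume than any other candidate of type I. It has $E=g^2/5+O(g)$, whereas every candidate of type II has $E\ge5g^2-C$. So it is the unique minimiser. The volume formula follows from $\vol=V_8-\pi^2/E$.

\smallskip
(ii) Now $5\mid g+2$. A pair $(g+2,b)$ of type I or III would have $5\mid b$, so there are none. The candidates are thus the pairs $(g,b)$ of type II, that is, the admissible pairs with $b\not\equiv\pm1\bmod5$. The least possible value of $|b|$ is $r_g$. By Lemma \ref{order}, only $(g,r_g)$ and $(g,-r_g)$ remain.

These two pairs have the same $Q$. Put $\psi=\arctan(r_g/g)$. Since
$$(1+3i)(1+2i)^4/25=(13-9i)/5,$$
the value of $h_W$ for $(g,\pm r_g)$ is $\frac{\pi^2}{120}(13\cos4\psi\pm9\sin4\psi)$. Therefore
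$$E(W(g,r_g))-E(W(g,-r_g))=\frac{3\pi^2}{20}\sin4\psi+O(g^{-2})=\frac{3\pi^2r_g}{5g}+O(g^{-2}).$$
This is positive for large $g$. So the minimiser is $W(g,-r_g)$, and it has $E=5g^2+O(1)$.

\smallskip
(iii) The candidates have type III with $a=g+2$. The pair $(a,b)$ has type III exactly when $(a,-b)$ has type I. So Lemmas \ref{smallb} and \ref{order} select $(g+2,-b_g)$, which has $E=5g^2+O(g)$.

\smallskip
(iv) If $n\notin\{1,5\}$ there are no candidates, by Lemma \ref{types}. If $n=5$ and $g\equiv3\bmod5$ there are none, as noted in (ii). This gives $v(g,n)\ge V_8$.

For equality we exhibit fibrations of $W$ and $\Wh$. By \eqref{genus}, an admissible class of type II on $W$ has fibre $\Sigma_{a,2}$. For $g>5$ we can take the class $(g,1)$ if $g\equiv0,\pm1\bmod5$, and $(g,5)$ otherwise. The class $(g+2,b_g)$ has fibre $\Sigma_{g,6}$. On $\Wh$, the class with values $1$ and $n-1\ge1$ on the meridians is fibred and has norm $n$ (see \cite{Th2}). The linking number is zero, so the fibre has $n$ boundary circles, and hence genus one.
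\end{proof}

\section{Knots of least volume}\label{sec.knots}

For $c\ge3$ let $T_c$ be the twist knot with $c$ crossings, so $T_3$ is the trefoil and $T_4$ is the figure eight knot. It has genus one. Its standard diagram is reduced and alternating, so its crossing number is $c$ (see \cite{Mu}). Let $\Delta^2=(\sigma_1\sigma_2\sigma_3\sigma_4)^5$ be the full twist. For $k\in\Z$ let $K_k$ be the closure of $\beta\Delta^{2k}$.

\begin{thm}\label{knots}
\leavevmode
\begin{enumerate}
\item[(i)] For every sufficiently large $c$ there is a unique hyperbolic knot of least volume with crossing number $c$. If $c\not\equiv\pm6\bmod20$ it is $T_c$, of volume $V_8-\pi^2/c^2+O(c^{-3})$. If $c=|20k+6|$ it is $K_k$, of volume $V_8-16\pi^2/c^2+O(c^{-3})$.
\item[(ii)] Let $g$ be sufficiently large. If $g\equiv1$ or $5\bmod10$, the unique hyperbolic knot of least volume with genus $g$ is the knot $K_k$ with $|10k+3|=g+2$. Otherwise every hyperbolic knot of genus $g$ has volume at least $V_8$.
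\end{enumerate}
\end{thm}

The main step is to classify the knots of small volume.

\begin{prop}\label{classification}
All but finitely many hyperbolic knots of volume less than $V_8$ are among the knots $T_c$ and $K_k$.
\end{prop}

\begin{proof}
Suppose there are infinitely many others. By Gordon and Luecke \cite{GL} their complements are distinct. By Proposition \ref{reduction} we may assume that they are all obtained from one manifold $N\in\{W,\Wh\}$, by filling the second cusp along distinct slopes $s_j$. The meridians of the knots are slopes $t_j$ on the first cusp, and filling both $t_j$ and $s_j$ gives $S^3$.

Since $S^3$ is not hyperbolic, the hyperbolic Dehn filling theorem puts $t_j$ in a finite set for all large $j$. So we may assume that $t_j=t$ is constant. Let $Y$ be the result of filling $t$ alone. Then $Y$ has more than one filling equal to $S^3$, so $Y$ is a solid torus, again by \cite{GL}.

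Suppose $N=\Wh$ and $t=(p,q)$. Then $H_1(Y;\Z)\cong\Z\oplus\Z/p$, so $p=\pm1$. If $q\ne0$ then $Y$ is the exterior of a nontrivial twist knot. Hence $t$ is the meridian. Each $s_j$ is then a slope $(1,q_j)$ on the unknotted second component, and our knots are twist knots.

Suppose $N=W$, so that $Y=W(a,b)$. As $H_1(Y;\Z)$ has no torsion, Lemma \ref{types} gives $d_1=5$. In particular $|a|\ne|b|$, and after a rotation we may assume that $(a,b)$ is admissible of type I. A solid torus fibres over the circle only with fibre a disc. So $a=2$, and then $b=1$. By \eqref{slope}, $t=\lambda_1$, the meridian of the closed braid in (W4). Thus $Y$ is the exterior of the axis, and each $s_j$ has the form $m+q_jl$. Filling along such a slope adds full twists to $\beta$, so our knots are among the $K_k$.

Both cases contradict the choice of the knots.
\end{proof}

Next we compute the invariants of the two families. Define
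\begin{equation}\label{rho}
\rho(T_c)=c-\tfrac32,\qquad\rho(K_k)=\left|5k+\tfrac75\right|.
\end{equation}

\begin{lem}\label{invariants}
\leavevmode
\begin{enumerate}
\item[(a)] The exterior of $K_k$ is $W(10k+3,-5k-1)$, whose filling slope has
$$w_k=(4+3i)k+(1+i).$$
The genus of $K_k$ is $|10k+3|-2$.
\item[(b)] If $k\ge1$ or $k\le-7$, then $K_k$ has crossing number $|20k+6|$.
\item[(c)] For large $c$ and $|k|$, the knots $T_c$ and $K_k$ are hyperbolic of volume less than $V_8$, and they satisfy $E=\rho^2+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (W4), $m=\lambda_2-\mu_2$ and $l=4\lambda_2-3\mu_2$. By (W1) these map to $x-3y$ and $5x-10y$. So the class vanishing on $m+ql$ is $(10q+3,5q+1)$. The reflection $y\mapsto-y$ exchanges the cusps, and it identifies the filling along $m+ql$ with $W(10q+3,-5q-1)$. Up to an overall sign this pair is admissible of type I, so the fibre has genus $|10q+3|-2$.

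This filling is the exterior of $K_{\varepsilon q}$, for a sign $\varepsilon$ that does not depend on $q$. A knot that is the closure of a positive $5$-braid with $e$ letters has genus $(e-4)/2$, by \cite{St}. Hence $K_1$ has genus $11$. The slopes with $q=1$ and $q=-1$ give genus $11$ and $5$ respectively, so $\varepsilon=1$. The formula for $w_k$ now follows from \eqref{slope}.

(b) The braid $\Delta^2$ is central, and each $\sigma_j^{-1}\Delta^2$ is a positive braid. So for $k\ge1$ the knot $K_k$, and for $k\le-7$ its mirror image, is the closure of $P\Delta^2$ with $P$ positive. This positive word has $e=|20k+6|$ letters, and the genus is $g=(e-4)/2$.

The rest is a standard argument. By Franks and Williams \cite{FW}, the closure of a positive $5$-braid containing a full twist has braid index $5$. By Yamada \cite{Ya}, every diagram of it has $s\ge5$ Seifert circles. If the diagram has $e'$ crossings, Seifert's algorithm gives $2g\le e'-s+1$. Hence $e'\ge2g+4=e$.

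(c) Filling $\Wh$ along $(1,q)$ gives the exterior of $T_{2q+2}$ for $q>0$, and of $T_{1-2q}$ for $q<0$. In both cases \eqref{data} gives
$$Q=\left(2q+\tfrac12\right)^2+\tfrac14=\rho(T_c)^2+\tfrac14.$$
For $K_k$ we have
$$Q=|w_k|^2=25k^2+14k+2=\rho(K_k)^2+\tfrac1{25}.$$
The claim follows from the hyperbolic Dehn filling theorem and Proposition \ref{expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
(i) For large $c$ the knot $T_c$ has volume less than $V_8$, so any minimiser does too. By Proposition \ref{classification} and Lemma \ref{invariants}(b), the only other knot of crossing number $c$ and volume less than $V_8$ is $K_k$ with $|20k+6|=c$. Such a $k$ exists exactly when $c\equiv\pm6\bmod20$, and it is then unique. By Lemma \ref{invariants}(c), $T_c$ has $E=c^2+O(c)$, while $K_k$ has $E=c^2/16+O(c)$. This identifies the minimiser and gives its volume.

(ii) Twist knots have genus one. So for large $g$, a knot of genus $g$ and volume less than $V_8$ must be $K_k$ with $|10k+3|=g+2$. Such a $k$ exists exactly when $g\equiv1$ or $5\bmod10$, and it is then unique.
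\end{proof}

\section{Knots determined by their volumes}\label{sec.det}

\begin{thm}\label{determined}
\leavevmode
\begin{enumerate}
\item[(i)] With finitely many exceptions, a hyperbolic knot of volume less than $V_8$ is the only hyperbolic knot with its volume.
\item[(ii)] For all $k$ outside a subset of $\Z$ of density zero, $S^3\setminus K_k$ is the only cusped hyperbolic manifold with its volume.
\end{enumerate}
\end{thm}

Part (i) comes from gaps between the values of $Q$. In part (ii) we must compare $w_k$ with all slopes, and we have no such gaps. Instead we use the term $h_N$ to confine a competing slope to a very small set, which rarely contains a lattice point.

As $|k|\to\infty$, the number $h_W(\arg w_k)$ tends to
$$\eta=\frac{\pi^2}{24}\cdot\frac{\re\big((1+3i)(4+3i)^4\big)}{625}=-\frac{\pi^2}{24}\cdot\frac{307}{125},$$
since $(4+3i)^4=-527+336i$.

\begin{lem}\label{directions}
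Let $N\in\{W,\Wh\}$ and $j\in\Q$, and suppose that $h_N(\theta_*)=\eta-j$.
\begin{enumerate}
\item[(a)] $h_N'(\theta_*)\ne0$.
\item[(b)] If $\theta_*$ is the argument of a nonzero $\alpha\in\Q(i)$, then $N=W$, $j=0$, and $\theta_*\equiv\arg(4+3i)\bmod\pi/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\zeta=\gamma_Ne^{4i\theta_*}$. If $\re\zeta$ is algebraic, then the rational number $j$ is an algebraic multiple of $\pi^2$. As $\pi$ is transcendental, this forces $j=0$ and $\re\zeta=-307/125$.

(a) At a critical point $\re\zeta=\pm|\gamma_N|$, which is $\pm\sqrt{10}$ or $\pm2$. These numbers are algebraic and differ from $-307/125$.

(b) Here $e^{2i\theta_*}=\alpha/\bar\alpha\in\Q(i)$, so $j=0$ and $\re\zeta=-307/125$. Since $307/125>2$, we must have $N=W$. Put $u=(4+3i)/(4-3i)$. Then $\zeta$ and $(1+3i)u^2$ have the same modulus and the same real part, so they are equal or conjugate. If they were conjugate, then
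$$\left(\frac{u\alpha}{\bar\alpha}\right)^2=\frac{1-3i}{1+3i}.$$
But $1+3i=(1+i)(2+i)$, so the right side has valuation $-1$ at the prime $2+i$, and it is not a square in $\Q(i)$. Hence $e^{4i\theta_*}=u^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{determined}]
The volumes of $T_c$ and $K_k$ tend to $V_8$ from below. So for large $c$ and $|k|$ they exceed the volumes of the finitely many exceptions in Propositions \ref{reduction} and \ref{classification}, and of any fixed finite set of hyperbolic knots in the two families.

\smallskip
(i) It remains to compare members of the two families with large indices. The numbers \eqref{rho} have fractional part $1/2$ for $T_c$, $2/5$ for $K_k$ with $k\ge0$, and $3/5$ for $K_k$ with $k<0$. So two different members have $|\rho-\rho'|\ge1/10$. By Lemma \ref{invariants}(c),
$$|E-E'|\ge(\rho+\rho')/10-O(1),$$
which is positive for large indices.

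\smallskip
(ii) We treat $k\to+\infty$. The case $k\to-\infty$ is the same, with $-w_k$ in place of $w_k$.

Let $M$ be a cusped hyperbolic manifold with the same volume as $K_k$. For large $k$ it is a filling of the first cusp of some $N\in\{W,\Wh\}$. Let $w,Q,\theta$ be the data of its slope, and put $j=Q-|w_k|^2$. Then $j\in\frac12\Z$, and $|j|\le2C$ by Proposition \ref{expansion}. So there are finitely many possibilities for $(N,j)$. The same proposition gives
\begin{equation}\label{match}
h_N(\theta)=h_W(\arg w_k)-j+O(k^{-2})=\eta-j+c_0/k+O(k^{-2})
\end{equation}
for a constant $c_0$.

For large $k$ it follows that $\theta$ is close, modulo $2\pi$, to one of the finitely many solutions $\theta_*$ of $h_N(\theta_*)=\eta-j$. It suffices to consider each triple $(N,j,\theta_*)$ separately. By Lemma \ref{directions}(a) and the inverse function theorem,
$$\theta=\theta_*+c_1/k+O(k^{-2}),$$
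where $c_1$ depends only on the triple. Let $A=1$ if $N=W$, and $A=2$ if $N=\Wh$. Then
$$|w|=\sqrt{A(|w_k|^2+j)}=\sqrt A\,\left(5k+\tfrac75\right)+O(1/k).$$
Combining the last two formulas,
\begin{equation}\label{line}
w=\alpha k+\delta+O(1/k),\qquad\alpha=5\sqrt A\,e^{i\theta_*},
\end{equation}
where the complex number $\delta$ also depends only on the triple.

Suppose $\alpha\notin\Q(i)$. Then the real or the imaginary part of $\alpha$ is irrational, and the corresponding part of $\alpha k+\delta$ is equidistributed modulo one, by Weyl's theorem. But $w\in\Z[i]$, so \eqref{line} places that part within $O(1/k)$ of an integer. This happens only for a set of $k$ of density zero.

Suppose $\alpha\in\Q(i)$. By Lemma \ref{directions}(b), $N=W$ and $j=0$, so $|w|=|w_k|$. Multiplying $w$ by a power of $i$ does not change $M$, so we may assume that $\theta_*=\arg(4+3i)$. Now $\theta$ and $\arg w_k$ are both close to $\theta_*$, where $h_W'\ne0$. So \eqref{match} gives $\theta-\arg w_k=O(k^{-2})$, and therefore $|w-w_k|=O(1/k)$. Both numbers are Gaussian integers, so $w=w_k$ for large $k$. Thus $M$ is the complement of $K_k$.
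\end{proof}

\section{Some open questions}\label{questions}

\begin{enumerate}
\item For which $g$ and $c$ do the conclusions of Theorems \ref{bundles} and \ref{knots} begin to hold? An answer along our lines needs control of the exceptions in Proposition \ref{reduction}(b) and an explicit error term in \eqref{NZ}.

\medskip
\item What are $v(g,3)$ and $v(g,4)$ for large $g$? What is the smallest knot of large genus $g\not\equiv1,5\bmod10$? We have shown only that these volumes are at least $V_8$.

\medskip
\item (Aaber--Dunfield \cite{AD}) Does every closed hyperbolic $3$-manifold with $b_1\ge2$ have volume at least $V_8$? This is the closed analogue of Proposition \ref{reduction}(a).

\medskip
\item Are infinitely many knot complements determined by their volumes amongst all hyperbolic $3$-manifolds, closed ones included?
\end{enumerate}

\end{document}
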